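\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{\lVert #1 \rVert}
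\newcommand{\ip}[1]{\langle #1 \rangle}

\title{Unitary representations of full groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the continuous unitary representations of ergodic full groups of types $\mathrm{II}_1$ and $\mathrm{III}$. Full groups are understood in a wide sense. They include the group $\Aut^*(\mu)$ of all non-singular transformations of a Lebesgue space, the isometry group of $L^p$ for $p \neq 2$, the randomization $L^0(\mu, H) \rtimes \Aut(\mu)$ of an arbitrary Polish group $H$, and Dye's full groups of countable equivalence relations. In type $\mathrm{III}$, every representation is induced from finite configurations of points. In type $\mathrm{II}_1$, the same is true after one splits off Schur functors of the Koopman representation. We deduce an explicit description of the unitary dual of $\Aut^*(\mu)$, and we show that the randomization of a Kazhdan group is Kazhdan, answering a question of Ibarluc\'ia.
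\end{abstract}

\maketitle

\section{Introduction}

Few non-locally compact groups have had all of their unitary representations determined. The classical cases are the infinite symmetric group (Lieberman~\cite{Lieberman}) and the infinite-dimensional unitary group (Kirillov~\cite{Kirillov}, Olshanski~\cite{Olshanski}). Tsankov~\cite{Tsankov} extended the first of these to a whole class. He proved that every unitary representation of an oligomorphic permutation group is a direct sum of irreducibles, each induced from a representation of a finite quotient of an open subgroup. Related classifications were later obtained by Chevalier and Hrushovski~\cite{CH} and by Barritault, Jahel and Joseph~\cite{BJJ}.

Oligomorphic groups belong to the larger class of Roelcke precompact Polish groups, which are the automorphism groups of $\aleph_0$-categorical metric structures \cite{BYT}. Much less is known about the representations of the connected groups in this class. Ibarluc\'ia's proof that all Roelcke precompact Polish groups have property (T) \cite{Ibarlucia} had to proceed without a classification, and the problem of finding one is raised in \cite{CH}.

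Apart from the unitary group, the basic connected examples come from measure theory: the group $\Aut(\mu)$ of measure-preserving transformations, the group $\Aut^*(\mu)$ of non-singular transformations, the isometry groups of $L^p$-spaces, and the randomizations of other Roelcke precompact groups \cite{IbarluciaRand}. Neretin determined the irreducible representations of $\Aut(\mu)$, and he related the representations of $\Aut^*(\mu)$ and of groups of measurable functions to semigroups of polymorphisms \cite{Neretin92, NeretinBook, Neretin13}. To our knowledge, no classification was available for $\Aut^*(\mu)$.

In this paper, we classify the representations of all the groups just listed. The only feature we use is that their elements can be cut and pasted along measurable sets, so the results apply equally to the full groups of Dye~\cite{Dye}, and to many other groups that are not Roelcke precompact.

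Let $(X, \mu)$ be a standard atomless probability space and let $H$ be a Polish group. Equip $\Aut^*(\mu)$ with the weak topology and $L^0(X, H)$ with the topology of convergence in measure, and consider the Polish groups
\[
G_H^* = L^0(X, H) \rtimes \Aut^*(\mu), \qquad G_H = L^0(X, H) \rtimes \Aut(\mu).
\]
An element $g = (h, T)$ acts on $X \times H$ by $(x, y) \mapsto (Tx, h(x)y)$. We write $\alpha(g) = T$ and $gx = Tx$. The \emph{support} of $g$ is the set of $x$ for which $Tx \neq x$ or $h(x) \neq 1$. Two elements $g, g'$ \emph{agree} on a set $A$ if $A$ is disjoint from $\supp(g^{-1}g')$.

\begin{defn} \label{df:full}
A subgroup $G \leq G_H^*$ is a \emph{full group} if it contains every element of $G_H^*$ that agrees with some element of $G$ on each piece of a countable partition of $X$. Sets $A, B \sub X$ are \emph{$G$-equivalent} if there are a countable partition $A = \bigsqcup_k A_k$ and $g_k \in G$ with $B = \bigsqcup_k g_k A_k$. The group $G$ is of \emph{type $\mathrm{II}_1$} if it preserves $\mu$ and is ergodic. It is of \emph{type $\mathrm{III}$} if all non-null sets are $G$-equivalent.
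\end{defn}

\noindent \textbf{Examples:}
\begin{enumerate}
\item[(i)] The group $G_H^*$ is of type $\mathrm{III}$. For trivial $H$, it is $\Aut^*(\mu)$. For $H = \T$, it is the isometry group of the complex space $L^p(\mu)$, $1 \leq p < \infty$, $p \neq 2$.
\item[(ii)] The group $G_H$, called the \emph{randomization} of $H$, is of type $\mathrm{II}_1$. For trivial $H$, it is $\Aut(\mu)$.
\item[(iii)] Let $\cR$ be an ergodic, non-singular, countable Borel equivalence relation on $X$, and let $[\cR]$ be the group of all $T \in \Aut^*(\mu)$ with graph contained in $\cR$. Then $[\cR]$ is of type $\mathrm{II}_1$ or $\mathrm{III}$ when $\cR$ is so in the usual sense.
\end{enumerate}

Every full group carries the \emph{uniform topology}, for which the sets $\{g : \mu(\supp g) < \delta\}$ form a basis at the identity. It is the usual Polish topology on $[\cR]$, and it is finer than the Polish topology on $G_H$ and $G_H^*$. For $A \sub X$, let $G_A$ be the group of elements of $G$ supported in $A$. Let $\Fin(X)$ be the Borel space of finite subsets of $X$, which we call \emph{configurations}.

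\begin{defn} \label{df:local}
A representation $\pi$ of a full group $G$ is \emph{local} if there is a projection-valued measure $E$ on $\Fin(X)$ such that, for every Borel set $A \sub X$, the projection onto the $G_A$-fixed vectors is $E\{F : F \cap A = \emptyset\}$.
\end{defn}

The measure $E$ is then unique, and it is a system of imprimitivity for $\pi$. So a local representation is the measurable counterpart of a representation induced from stabilizers of finite sets. Not every representation is local: the Koopman representation of $\Aut(\mu)$ on the space $L^2_0(\mu)$ of functions of mean zero is not. For a Young diagram $\lambda$, let $\tau_\lambda$ be the representation of $\Aut(\mu)$ obtained by applying the Schur functor $\mathbb{S}_\lambda$ to $L^2_0(\mu)$. The empty diagram gives the trivial representation. Our main theorem says that the $\tau_\lambda$ account for all failures of locality.

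\begin{theorem} \label{th:main}
Let $G$ be a full group and let $\pi$ be a unitary representation of $G$, continuous for the uniform topology.
\begin{enumerate}
\item[(i)] If $G$ is of type $\mathrm{III}$, then $\pi$ is local.
\item[(ii)] If $G$ is of type $\mathrm{II}_1$, then
\[
\pi \cong \bigoplus_\lambda \, (\tau_\lambda \circ \alpha) \otimes \sigma_\lambda,
\]
where the $\sigma_\lambda$ are local representations. The intertwiners between two such sums are exactly the direct sums of intertwiners between the corresponding $\sigma_\lambda$. In particular, $\pi$ determines the $\sigma_\lambda$.
\end{enumerate}
\end{theorem}

The local representations can be written down in each of the examples. For $G_H$, put $L = H$ and $\ell(g, x) = h(x)$. For $G_H^*$, put $L = H \times \R$ and $\ell(g, x) = (h(x), \log T'(x))$, where $T'$ is the Radon--Nikodym derivative of $T$. Let $\rho$ be a representation of $L \wr S_n = L^n \rtimes S_n$ on a Hilbert space $\cK$. On the space of all $f \in L^2(X^n; \cK)$ with $f(sx) = \rho(s) f(x)$ for $s \in S_n$, define
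\begin{equation} \label{eq:sigma}
(\sigma_\rho(g) f)(gx) = \prod_{i=1}^n T'(x_i)^{-1/2} \cdot \rho\big(\ell(g, x_1), \ldots, \ell(g, x_n)\big) f(x).
\end{equation}
Call $\rho$ \emph{reduced} if $n = 0$ or if the first copy of $L$ fixes no non-zero vector.

\begin{theorem} \label{th:wreath}
Let $H$ be any Polish group, and give $G_H^*$ and $G_H$ their Polish topologies.
\begin{enumerate}
\item[(i)] The unitary representations of $G_H^*$ are exactly the sums $\bigoplus_{n \geq 0} \sigma_{\rho_n}$, where $\rho_n$ is a representation of $(H \times \R) \wr S_n$.
\item[(ii)] The unitary representations of $G_H$ are exactly the sums $\bigoplus_{\lambda, n} (\tau_\lambda \circ \alpha) \otimes \sigma_{\rho_{\lambda, n}}$, where $\rho_{\lambda, n}$ is a reduced representation of $H \wr S_n$.
\end{enumerate}
In both cases, the intertwiners between two such sums are exactly the direct sums of intertwiners between the corresponding representations of the wreath products.
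\end{theorem}

For $s \in \R$, let $\kappa_s$ be the representation of $\Aut^*(\mu)$ on $L^2(\mu)$ given by $(\kappa_s(T) f)(Tx) = T'(x)^{-1/2 + is} f(x)$.

\begin{cor} \label{c:nonsing}
The group $\Aut^*(\mu)$ is of type~$\mathrm{I}$, and each of its representations on a separable Hilbert space is a direct integral of irreducibles. The irreducible representations are, without repetitions,
\[
\mathbb{S}_{\lambda_1}(\kappa_{s_1}) \otimes \cdots \otimes \mathbb{S}_{\lambda_k}(\kappa_{s_k}),
\]
where $k \geq 0$, $s_1 < \cdots < s_k$ are real numbers, and $\lambda_1, \ldots, \lambda_k$ are non-empty Young diagrams.
\end{cor}

The isometry group of $L^p$ has the same description, with $\Z \times \R$ in place of $\R$ as the parameter space. For Dye's groups, the local representations come from representations of the groupoid of bijections between configurations that move each point within its $\cR$-class; see Theorem~\ref{th:dye}. Earlier work on these groups concerns characters (Dudko~\cite{Dudko}) and non-free measure-preserving actions (Carderi, Giraud and Le Ma\^itre~\cite{CGLM}).

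As an application, we answer a question of Ibarluc\'ia \cite[Introduction]{Ibarlucia}.

\begin{theorem} \label{th:T}
If a Polish group $H$ has property (T), then so does its randomization $G_H$. If $H$ has a finite Kazhdan set, then so does $G_H$.
\end{theorem}

Several ingredients have precedents. The representations \eqref{eq:sigma} are measurable versions of those that Vershik, Gelfand and Graev~\cite{VGG} attached to diffeomorphism groups. Spectral measures on configurations appear in the work of Ismagilov~\cite{Ismagilov}, and Solecki's classification for $L^0(\mu, \T)$ \cite{Solecki} is also in terms of measures on finite powers of $X$. The compression argument in type $\mathrm{III}$ is a form of Mautner's phenomenon. The main difficulty lies in type $\mathrm{II}_1$, where we construct a hidden representation of $\Aut(\mu)$ in the von Neumann algebra generated by $\pi$. It is obtained as a limit, in the spirit of Olshanski's semigroup method, and the convergence rests on a probabilistic argument (Proposition~\ref{p:regular}). We do not obtain a classification for arbitrary Roelcke precompact groups, and we do not treat type $\mathrm{II}_\infty$.

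Section~\ref{s:full} collects two elementary facts about full groups. In Section~\ref{s:config}, we attach a random configuration to every representation and settle type $\mathrm{III}$. Section~\ref{s:pmp} contains the factorization in type $\mathrm{II}_1$. Local representations are computed in Section~\ref{s:local}, and the classification is completed in Section~\ref{s:end}. Section~\ref{s:T} deals with property (T).

\subsection*{Notation}
Representations are unitary and strongly continuous. For a general full group, continuity refers to the uniform topology. From Section~\ref{s:local} on, for $G_H$, $G_H^*$, $\Aut(\mu)$ and $\Aut^*(\mu)$, it refers to the Polish topology. Subsets of $X$ are Borel, and relations between them hold up to null sets. Partitions are finite from now on, and their elements are called \emph{cells}. If $I$ is a set of cells, $[I]$ is its union. The set of configurations of size $n$ is $X^{[n]}$.

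\section{Full groups} \label{s:full}

If $g \in G$ and $gA = A$, then the element that agrees with $g$ on $A$ and with the identity elsewhere lies in $G_A$. The groups $G_A$ and $G_B$ commute when $A \cap B = \emptyset$, and $g G_A g^{-1} = G_{gA}$.

\begin{lemma} \label{l:move}
Let $(A_i)$ and $(B_i)$ be two partitions of a set $C$. Suppose either that $G$ is of type $\mathrm{II}_1$ and $\mu(A_i) = \mu(B_i)$ for all $i$, or that $G$ is of type $\mathrm{III}$ and all $A_i, B_i$ are non-null. Then there is $g \in G_C$ with $gA_i = B_i$ for all $i$.
\end{lemma}
\begin{proof}
In type $\mathrm{II}_1$, sets $A, B$ of equal measure are $G$-equivalent. Indeed, take a maximal family of disjoint non-null sets in $A$ that are sent by elements of $G$ to disjoint sets in $B$. The two remainders have equal measure, so they are null by ergodicity and maximality. Thus in both cases $A_i$ is $G$-equivalent to $B_i$. Glue these equivalences with the identity on $X \sm C$.
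\end{proof}

\begin{lemma} \label{l:bounded}
Let $G$ be of type $\mathrm{II}_1$ and let $A = A^1 \sqcup \cdots \sqcup A^m$, $m \geq 2$. Every element of $G_A$ is a product of at most $m^2$ elements of $\bigcup_{i<j} G_{A^i \cup A^j}$.
\end{lemma}
\begin{proof}
Let $g \in G_A$ and put $D_j = gA^1 \cap A^j$ for $j > 1$. Split $A^1 \sm gA^1$ into sets $D_j'$ with $\mu(D'_j) = \mu(D_j)$, and let $s_j \in G_{D_j \cup D_j'}$ exchange $D_j$ and $D_j'$. Then $s_2 \cdots s_m g$ preserves $A^1$. After a further multiplication by an element of $G_{A^1}$, it is supported in $A^2 \cup \cdots \cup A^m$. Continue inductively.
\end{proof}

Recall also that the sets $\{T : \mu(c \sm Tc) < \delta \text{ for all } c \in \cP\}$, for $\cP$ a partition of $X$ and $\delta > 0$, form a basis at the identity of $\Aut(\mu)$.

\section{The random configuration of a representation} \label{s:config}

Fix a full group $G$ and a representation $\pi$ on a Hilbert space $\cH$. If $P$ is the projection onto the vectors fixed by a subgroup $K$, then $P\xi$ lies in the closed convex hull of $\pi(K)\xi$. Hence
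\begin{equation} \label{eq:hull}
\nm{\xi - P\xi} \leq \sup_{g \in K} \nm{\pi(g)\xi - \xi} \leq 2\nm{\xi - P\xi}.
\end{equation}
Let $P_A$ be the projection onto the $G_A$-fixed vectors. By \eqref{eq:hull} and continuity,
\begin{equation} \label{eq:small}
P_A \to 1 \text{ strongly as } \mu(A) \to 0.
\end{equation}
The projections $P_A$ and $P_B$ commute when $A$ and $B$ are disjoint. For a partition $\cP$ of $A$, the projection $\prod_{c \in \cP} P_c$ increases when $\cP$ is refined. Put
\[
Q_A = \lim_{\cP} \prod_{c \in \cP} P_c,
\]
where the limit is taken along the net of all partitions of $A$. Then $Q_A \geq P_A$ and $\pi(g) Q_A \pi(g)^{-1} = Q_{gA}$. We have $Q_{A \cup B} = Q_A Q_B$ for disjoint $A, B$. Decomposing $A \cup B$ into three disjoint sets, we see that this identity holds for all $A, B$, and in particular the $Q_A$ commute. By \eqref{eq:hull},
\begin{equation} \label{eq:charQ}
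Q_A \xi = \xi \iff \lim_{\cP} \, \sup \Big\{ \nm{\pi(g)\xi - \xi} : g \in \prod_{c \in \cP} G_c \Big\} = 0.
\end{equation}

\begin{prop} \label{p:pvm}
There is a unique projection-valued measure $E$ on $\Fin(X)$ such that $Q_A = E\{F : F \cap A = \emptyset\}$ for all Borel sets $A$. It satisfies $\pi(g) E(S) \pi(g)^{-1} = E(gS)$.
\end{prop}
\begin{proof}
Identify $X$ with the Cantor space, and let $\mathcal{C}_k$ be its partition into cylinders of length $k$. For $I \sub \mathcal{C}_k$, the projections $\prod_{c \in I}(1 - Q_c) \prod_{c \notin I} Q_c$ are mutually orthogonal and sum to $1$. They are consistent as $k$ varies. So they define a projection-valued measure $E$ on the compact space of closed subsets of $X$, and $Q_A = E\{F : F \cap A = \emptyset\}$ for clopen $A$.

Let $\xi$ be a unit vector and let $p$ be the mass that $\ip{E(\cdot)\xi, \xi}$ gives to infinite sets. Form a random clopen set $B$ by including each cell of $\mathcal{C}_k$ independently with probability $\delta^2$. Then $\mu(B) > \delta$ with probability at most $\delta$. A fixed infinite set meets $B$ with probability tending to $1$ as $k \to \infty$. Therefore
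\[
p \leq \liminf_k \EE \nm{\xi - Q_B \xi}^2 \leq \delta + \sup_{\mu(B) \leq \delta} \nm{\xi - Q_B \xi}^2.
\]
By \eqref{eq:small}, $p = 0$. Thus $E$ is carried by $\Fin(X)$.

If $A_k$ converges monotonically to $A$, then $Q_{A_k} \to Q_A$ by \eqref{eq:small} and multiplicativity. Also, a finite set misses $A$ if and only if it misses $A_k$ for all large $k$. The monotone class theorem now gives the formula for all Borel $A$. The events $\{F \cap A = \emptyset\}$ are closed under intersections and generate the Borel $\sigma$-algebra, which yields uniqueness and equivariance.
\end{proof}

It follows that $\pi$ is local if and only if $P_A = Q_A$ for all $A$, or equivalently, $P_{A \cup B} = P_A P_B$ for all disjoint $A, B$.

\begin{proof}[Proof of Theorem~\ref{th:main}~(i)]
Let $A, B$ be disjoint non-null sets, let $\xi$ be fixed by $G_A$ and $G_B$, and let $g \in G_{A \cup B}$. We need to show that $g$ fixes $\xi$.

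Suppose first that $\supp g$ misses a non-null subset of $A$ and a non-null subset of $B$. By Lemma~\ref{l:move}, we can find $a \in G_A G_B$ for which $a(\supp g)$ has arbitrarily small measure. Since
\[
\nm{\pi(g)\xi - \xi} = \nm{\pi(aga^{-1})\xi - \xi},
\]
continuity gives $\pi(g)\xi = \xi$.

In general, choose a small set $C \sub A \cup B$ that meets both $A$ and $B$ in non-null sets. Choose a small set $D \sub A \cup B$ that properly contains $C \cup gC$. The sets $D \sm gC$ and $D \sm C$ are $G$-equivalent, so some $s \in G_D$ agrees with $g^{-1}$ on $gC$. The support of $sg$ misses $C$, so $sg$ fixes $\xi$. As $\mu(D)$ can be made arbitrarily small, $g$ fixes $\xi$ too.
\end{proof}

\section{Representations of measure-preserving full groups} \label{s:pmp}

Throughout this section, $G$ is of type $\mathrm{II}_1$ and partitions are partitions of $X$. If $\cP$ is a partition and $I \sub \cP$, let $E_I$ be the spectral projection of the event that $F$ meets exactly the cells in $I$. If $\supp g$ is disjoint from $[I]$, then $g$ fixes every configuration in this event, so $\pi(g)$ commutes with $E_I E(S)$ for every $S$. In particular,
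\begin{equation} \label{eq:commute}
P_B \text{ commutes with } E_I \text{ whenever } B \cap [I] = \emptyset.
\end{equation}
If $\cP'$ refines $\cP$ and $J \sub \cP'$, let $[J]^{\cP}$ be the union of the cells of $\cP$ that contain a cell of $J$.

Say that $\xi \in \cH$ is \emph{$\cP$-regular} if $P_B \xi = Q_B \xi$ for every set $B$ contained in a cell of $\cP$. The $\cP$-regular vectors form a closed subspace, which increases when $\cP$ is refined. The next proposition is the key step. It rules out the possibility that $G$ acts non-trivially on every punctured neighborhood of a point of the configuration.

\begin{prop} \label{p:regular}
The vectors that are $\cP$-regular for some $\cP$ are dense in $\cH$.
\end{prop}
\begin{proof}
Suppose that a unit vector $\xi$ is orthogonal to all of them.

\begin{claim*}
For every partition $\cP$ and $\eta > 0$, there is a refinement $\cP'$ of $\cP$ such that
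\[
\sum_{J \sub \cP'} \nm{P_{[J]^{\cP} \sm [J]} E_J \xi}^2 < \eta^2.
\]
\end{claim*}
\begin{proof}
For a refinement $\cQ$ of $\cP$, consider the projection
\[
S = \sum_{I \sub \cP} E_I \prod_{c \in \cQ,\ c \cap [I] = \emptyset} P_c.
\]
As $\cQ$ is refined, the inner product of projections tends to $Q_{X \sm [I]} \geq E_I$. So we can fix $\cQ$ with $\nm{\xi - S\xi} < \eta/2$. For a refinement $\cP'$ of $\cQ$, define projections
\[
R = \sum_{J \sub \cP'} E_J \prod_{c \in \cQ} P_{c \sm [J]}, \qquad N = \sum_{J \sub \cP'} E_J P_{[J]^{\cP} \sm [J]}.
\]
The projection $R$ decreases when $\cP'$ is refined. A vector $\zeta$ that lies in the range of $R$ for every $\cP'$ is $\cQ$-regular. To see this, let $B \sub c \in \cQ$ and choose $\cP'$ so that $B$ is a union of its cells. Then $Q_B \zeta$ is the sum of the $E_J \zeta$ with $[J] \cap B = \emptyset$, and each of these vectors is fixed by $G_{c \sm [J]} \supseteq G_B$. Consequently $R\xi \to 0$, and we can fix $\cP'$ with $\nm{R\xi} < \eta/2$.

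Every cell of $\cQ$ is contained in $[J]^{\cP}$ or disjoint from it. By \eqref{eq:commute}, $N$ and $S$ commute and $NS \leq R$. Hence $\nm{N\xi} \leq \nm{R\xi} + \nm{\xi - S\xi} < \eta$.
\end{proof}

Fix $m \geq 2$ and put $\kappa = 1/(2m^6)$. Choose $K$ and then $\eta$ so that $(1 - \kappa)^K + K\eta^2 < 1/4$. Apply the claim $K$ times to obtain successively finer partitions $\cP_0, \cP_1, \ldots, \cP_K$. For $J \sub \cP_K$ and $1 \leq k \leq K$, put
\[
A_k(J) = [J]^{\cP_{k-1}} \sm [J]^{\cP_k}.
\]
For fixed $J$, these sets are unions of cells of $\cP_K$, pairwise disjoint and disjoint from $[J]$. By the claim and \eqref{eq:commute},
\begin{equation} \label{eq:annuli}
\sum_{J \sub \cP_K} \nm{P_{A_k(J)} E_J \xi}^2 < \eta^2 \quad \text{for } k = 1, \ldots, K.
\end{equation}

Split every cell of $\cP_K$ into $m$ parts of equal measure. Number the parts by $1, \ldots, m$ uniformly at random, independently in different cells. For a union of cells $A$, let $A^i$ be the union of its parts numbered $i$. Put $B = X^1 \cup X^2$, so that $\mu(B) = 2/m$. By Lemma~\ref{l:bounded} and \eqref{eq:hull}, every vector $\zeta$ satisfies
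\[
\nm{\zeta - P_A \zeta}^2 \leq 4m^4 \sum_{i < j} \nm{\zeta - P_{A^i \cup A^j} \zeta}^2.
\]
Each $A^i \cup A^j$ has the same distribution as $B \cap A$. Taking expectations gives the operator inequality
\[
\EE\, P_{B \cap A} \leq 1 - \kappa(1 - P_A).
\]
For fixed $J$, the random sets $B \cap A_k(J)$ are independent, and operators attached to different values of $k$ commute. Therefore
\[
\EE\, P_{B \sm [J]} \leq \prod_k \EE\, P_{B \cap A_k(J)} \leq \prod_k \big(1 - \kappa(1 - P_{A_k(J)})\big) \leq (1 - \kappa)^K + \sum_k P_{A_k(J)}.
\]
If $\zeta$ is fixed by $G_B$, then $E_J \zeta$ is fixed by $G_{B \sm [J]}$. Thus $P_B \leq \sum_J E_J P_{B \sm [J]}$. Combining this with \eqref{eq:annuli}, we get
\[
\EE \nm{P_B \xi}^2 \leq (1 - \kappa)^K + K\eta^2 < 1/4.
\]
So for every $m$ there is a set $B$ of measure $2/m$ with $\nm{P_B \xi} < 1/2$. This contradicts \eqref{eq:small}.
\end{proof}

A \emph{system} consists of a partition $\cP$ and elements $g_I \in G_{X \sm [I]}$ for $I \sub \cP$. Its \emph{operator} is
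\[
U = \sum_{I \sub \cP} \pi(g_I) E_I.
\]
This is a unitary that commutes with $E$. It moves the space $X$ while keeping the configuration in place. A system can be transferred to any finer partition without changing its operator. After passing to a common refinement, systems can be multiplied and inverted termwise, and these operations correspond to products and inverses of operators.

\begin{lemma} \label{l:systems}
For every $\xi \in \cH$ and $\eps > 0$, there is a neighborhood $V$ of the identity in $\Aut(\mu)$ with the following property. If a system satisfies $\alpha(g_I) \in V$ whenever $E_I \xi \neq 0$, then its operator satisfies $\nm{U\xi - \xi} < \eps$.
\end{lemma}
\begin{proof}
Replacing $g_I$ by $1$ when $E_I \xi = 0$, we may restrict attention to systems with $\alpha(g_I) \in V$ for all $I$. By Proposition~\ref{p:regular}, we may then assume that $\xi$ is $\cP$-regular for some $\cP$ with non-null cells. Choose $\delta > 0$ and a set $D$ with $\mu(D \cap c) = \delta$ for all $c \in \cP$ and $\nm{\xi - P_D \xi} < \eps/2$. Put
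\[
V = \{T : \mu(c \sm Tc) < \delta \text{ for all } c \in \cP\}.
\]
Consider a system with all $\alpha(g_I) \in V$. We may assume that its partition refines $\cP$ and $\{D, X \sm D\}$. Put $\xi_I = E_I \xi$. For $c \in \cP$, we have $\xi_I = E_I Q_{c \sm [I]} \xi = E_I P_{c \sm [I]} \xi$. Hence $\xi_I$ is fixed by the group
\[
K_I = \prod_{c \in \cP} G_{c \sm [I]}.
\]

Suppose that $[I] \cap D = \emptyset$, and write $g = g_I$. The two families $(c \sm gc)_{c \in \cP}$ and $(gc \sm c)_{c \in \cP}$ partition the same set $C$, which is disjoint from $[I]$, and corresponding sets have equal measure. By Lemma~\ref{l:move}, there is $s \in G_C$ with $s(gc \sm c) = c \sm gc$ for all $c$. Then $sg$ preserves every cell of $\cP$, so $sg \in K_I$. Since $\mu(C \cap c) < \delta$ for all $c$, there is also $u \in K_I$ with $uC \sub D$. Thus
\[
\nm{\pi(g)\xi_I - \xi_I} = \nm{\pi(s^{-1})\xi_I - \xi_I} = \nm{\pi(us^{-1}u^{-1})\xi_I - \xi_I} \leq 2\nm{\xi_I - P_D \xi_I}.
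\]
For the remaining $I$, we use the trivial bound $2\nm{\xi_I}$. The vectors $\pi(g_I)\xi_I - \xi_I$ are mutually orthogonal. Using \eqref{eq:commute} and $P_D \leq Q_D$, we obtain
\[
\nm{U\xi - \xi}^2 \leq 4\nm{(Q_D - P_D)\xi}^2 + 4\nm{(1 - Q_D)\xi}^2 = 4\nm{\xi - P_D \xi}^2 < \eps^2. \qedhere
\]
\end{proof}

\begin{lemma} \label{l:sameQ}
Suppose that $\pi(g) = \tau(\alpha(g))\sigma(g)$, where $\tau$ is a representation of $\Aut(\mu)$, continuous for the weak topology, and $\sigma$ is a representation of $G$ that commutes with $\tau$. Then $\pi$ and $\sigma$ have the same projections $Q_A$.
\end{lemma}
\begin{proof}
We have $\nm{\pi(g)\xi - \sigma(g)\xi} = \nm{\tau(\alpha(g))\xi - \xi}$. The supremum of this quantity over $g \in \prod_{c \in \cP} G_c$ tends to $0$ along the partitions $\cP$ of $A$. Now apply \eqref{eq:charQ}.
\end{proof}

\begin{prop} \label{p:factor}
There are a representation $\tau$ of $\Aut(\mu)$, continuous for the weak topology, and a local representation $\sigma$ of $G$, which commute and satisfy $\pi(g) = \tau(\alpha(g))\sigma(g)$. Every intertwiner between two representations of $G$ intertwines their factors $\tau$ and their factors $\sigma$.
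\end{prop}
\begin{proof}
The subspaces $E(X^{[n]})\cH$ are invariant, so we may assume that $E$ is carried by $X^{[n]}$. Then only sets $I$ with $|I| \leq n$ matter. Say that a sequence of systems \emph{tends to} $T \in \Aut(\mu)$ if, for every neighborhood $V$ of $T$, all but finitely many of the systems satisfy $\alpha(g_I) \in V$ for all $|I| \leq n$.

Such sequences exist. Let $\cQ$ be a partition, and take a partition $\cP$ with small cells. Given $I \sub \cP$, put $Y = X \sm [I]$. By Lemma~\ref{l:move}, some $g_I \in G_Y$ sends $c \cap Y \cap T^{-1}Y$ onto its image under $T$ for every $c \in \cQ$. Then $\mu(g_I c \mathbin{\triangle} Tc) \leq 4\mu([I])$, which is uniformly small for $|I| \leq n$.

Let $U_k$ be the operators of a sequence of systems tending to $T$. Applying Lemma~\ref{l:systems} to $U_l^{-1}U_k$ shows that $(U_k\xi)$ is a Cauchy sequence for every $\xi$. Let $\tau(T)$ be the strong limit of $U_k$. By interleaving two sequences, we see that it depends only on $T$. Products of systems tending to $T$ and $T_1$ tend to $TT_1$, and $\tau(1) = 1$. So $\tau$ is a unitary representation, and it is continuous by Lemma~\ref{l:systems}. Conjugating systems by $g \in G$ gives
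\begin{equation} \label{eq:covar}
\pi(g)\tau(T)\pi(g)^{-1} = \tau(\alpha(g) T \alpha(g)^{-1}).
\end{equation}

Put $\sigma(g) = \tau(\alpha(g))^{-1}\pi(g)$. By \eqref{eq:covar}, $\sigma(g)$ commutes with $\tau$. It follows that $\sigma$ is a homomorphism, and it is clearly continuous.

Let $g \in G_A$. In a sequence of systems tending to $\alpha(g)$, we may use partitions that refine $\{A, X \sm A\}$ and take $g_I = g$ whenever $[I] \cap A = \emptyset$. This shows that $\tau(\alpha(g))Q_A = \pi(g)Q_A$. So $\sigma(G_A)$ fixes the range of $Q_A$. By Lemma~\ref{l:sameQ}, $Q_A$ is also the projection $Q_A$ of $\sigma$. Hence the projections $P_A$ and $Q_A$ of $\sigma$ coincide, and $\sigma$ is local.

Finally, an intertwiner between representations of $G$ intertwines the projections $P_A$, hence the $Q_A$, the measures $E$, and the operators of all systems.
\end{proof}

If $\pi$ is continuous for a coarser group topology for which $\alpha$ is continuous, then so is $\sigma$.

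\section{Local representations} \label{s:local}

Let $\sigma$ be a local representation of $G$, with measure $E$. It is the direct sum of its restrictions to the subspaces $E(X^{[n]})\cH$, and every intertwiner between local representations intertwines their measures. We shall repeatedly use the following consequence of Definition~\ref{df:local}:
\begin{equation} \label{eq:germ}
\text{if $g$ and $g'$ agree on $A$, then $\sigma(g) = \sigma(g')$ on the range of $E\{F : F \sub A\}$.}
\end{equation}

\subsection{Semidirect products}
Let $G$ be $G_H$ or $G_H^*$, and let $L$ and $\ell$ be as in the introduction. The map $\ell$ is a cocycle: $\ell(gg', x) = \ell(g, g'x)\ell(g', x)$. So \eqref{eq:sigma} defines a representation. It is continuous, because $g_k \to g$ implies that $\ell(g_k, \cdot) \to \ell(g, \cdot)$ in measure and that the derivatives converge in $L^1$. We regard $\Aut(\mu)$ as a subgroup of $G$.

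\begin{prop} \label{p:wreath}
The local representations of $G_H^*$ are exactly the sums $\bigoplus_n \sigma_{\rho_n}$, where $\rho_n$ is a representation of $L \wr S_n$. The same is true for $G_H$, with $\rho_n$ reduced. The intertwiners between two such sums are the operators that act pointwise through intertwiners of the $\rho_n$.
\end{prop}
\begin{proof}
Let $\sigma$ be local, with $E$ carried by $X^{[n]}$. The case $n = 0$ is trivial, so let $n \geq 1$. Take $X = [0, 1)$ with Lebesgue measure.

A \emph{box} is a tuple $\bA = (A_1, \ldots, A_n)$ of disjoint non-null sets whose union is not conull. We identify it with the product $\prod A_i$, and also with the set of configurations that have one point in each $A_i$. Put $\vol \bA = \prod \mu(A_i)$ and $\cH(\bA) = E(\bA)\cH$. Let $K_{\bA} \leq \Aut(\mu)$ be the product of the groups of measure-preserving transformations of the $A_i$, and let $\cK(\bA)$ be the space of $K_{\bA}$-fixed vectors in $\cH(\bA)$.

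\smallskip \noindent \emph{Step 1: one box.}
We claim that $\cH(\bA) \cong L^2(\bA; \cK_0)$ for some Hilbert space $\cK_0$, in such a way that $E$ acts by multiplication and $K_{\bA}$ acts by composition. After conjugating by an element of $\Aut(\mu)$, we may assume that the $A_i$ are intervals. Regard them as circles. Their rotations form a compact subgroup of $K_{\bA}$ that acts simply transitively on $\bA$. Mackey's imprimitivity theorem \cite{Mackey} gives an isomorphism for which $E$ acts by multiplication and rotations act by composition.

Suppose that $T \in K_{\bA}$ is an interval exchange on each $A_i$. Then $\bA$ splits into finitely many boxes on each of which $T$ agrees with a rotation. By \eqref{eq:germ}, $T$ acts by composition. Such $T$ are dense in $K_{\bA}$, which proves the claim.

In particular, $\cK(\bA)$ consists of the constant functions. For $\bA' \sub \bA$, the projection $E(\bA')$ maps $\cK(\bA)$ bijectively onto $\cK(\bA')$, and it multiplies squared norms by $\vol \bA' / \vol \bA$.

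\smallskip \noindent \emph{Step 2: the fiber.}
Let $\cK$ be the space of families $\xi = (\xi_{\bA})$, indexed by all boxes, with $\xi_{\bA} \in \cH(\bA)$ and
\[
E(\bA')\xi_{\bA} = \xi_{\bA'} \ \text{ for } \bA' \sub \bA, \qquad \sigma(T)\xi_{\bA} = \xi_{T\bA} \ \text{ for } T \in \Aut(\mu).
\]
We show that for each box $\bA$, the map $\xi \mapsto \xi_{\bA}$ is a bijection $\cK \to \cK(\bA)$. Let $\eta \in \cK(\bA)$. Given a box $\bB$, choose $\bB' \sub \bB$ and $T \in \Aut(\mu)$ with $T^{-1}\bB' \sub \bA$. We are forced to let $\xi_{\bB}$ be the vector in $\cK(\bB)$ with
\[
E(\bB')\xi_{\bB} = \sigma(T) E(T^{-1}\bB')\eta.
\]
This vector does not change when $\bB'$ is shrunk. Two choices of $\bB'$ with the same side lengths differ by an element of $K_{\bB}$. Two choices of $T^{-1}$ differ on $\bB'$ by an element of $K_{\bA}$. So by \eqref{eq:germ}, $\xi_{\bB}$ is independent of the choices, and the resulting family lies in $\cK$. The quantity $\nm{\xi}^2 = \nm{\xi_{\bA}}^2 / \vol \bA$ does not depend on $\bA$, and it makes $\cK$ a Hilbert space.

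\smallskip \noindent \emph{Step 3: the action on the fiber.}
The group $S_n$ acts on boxes by permuting their sides. Put $(\rho(s)\xi)_{\bA} = \xi_{s^{-1}\bA}$.

Let $l \in L^n$. Say that $g \in G$ has \emph{type $l$ on $\bA$} if $\ell(g, \cdot) = l_i$ on $A_i$ for each $i$. Such elements exist on every sufficiently small box. They satisfy $gK_{\bA}g^{-1} = K_{g\bA}$, so $\sigma(g)$ maps $\cK(\bA)$ onto $\cK(g\bA)$. Define a unitary $\rho(l)$ on $\cK$ by
\begin{equation} \label{eq:rho}
(\rho(l)\xi)_{g\bA} = \Big(\frac{\vol g\bA}{\vol \bA}\Big)^{1/2} \sigma(g)\xi_{\bA}.
\end{equation}
The result does not change when $\bA$ is shrunk. Suppose that $g'$ has type $l$ on $T\bA$, where $T \in \Aut(\mu)$. Then $g'Tg^{-1}$ has trivial type on $g\bA$, so it agrees there with an element of $\Aut(\mu)$. Hence $g'$ defines the same operator, and $\rho(l)$ is well defined. Types multiply under composition, and $g$ has type $l$ on $\bA$ if and only if it has type $sl$ on $s\bA$. So $\rho$ is a representation of the abstract group $L \wr S_n$.

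To check continuity, fix a box $\bA$ whose sides are intervals separated by gaps, and a box $\bB$ whose sides are neighborhoods of those of $\bA$. If $l \to 1$, we can choose $g_l \to 1$ in $G$, piecewise affine on $X$ and of type $l$ on $\bA$, with $g_l\bA \sub \bB$. Then $\xi_{g_l\bA} = E(g_l\bA)\xi_{\bB} \to \xi_{\bA}$, and \eqref{eq:rho} gives $\ip{\rho(l)\xi, \xi} \to \nm{\xi}^2$.

\smallskip \noindent \emph{Step 4: identification with $\sigma_\rho$.}
By Steps~1 and~2, the rule $1_{\bA} \otimes \xi \mapsto \xi_{\bA}$ defines a unitary $L^2(\bA; \cK) \to \cH(\bA)$ for each box, and these unitaries agree on overlaps. Each of the $n!$ chambers $\{x_{s(1)} < \cdots < x_{s(n)}\}$ is a countable union of boxes and is in bijection with $X^{[n]}$. So we obtain an operator $W \colon L^2(X^n; \cK) \to \cH$ whose restriction to each chamber is unitary. We have $W(1_{s\bA} \otimes \rho(s)\xi) = W(1_{\bA} \otimes \xi)$. Hence the restriction of $W$ to the $S_n$-equivariant functions is a scalar multiple of a unitary. By \eqref{eq:rho}, $W$ intertwines the operator \eqref{eq:sigma} with $\sigma(g)$ whenever $\ell(g, \cdot)$ takes finitely many values. Such $g$ are dense in $G$. Therefore $\sigma \cong \sigma_\rho$, and $E$ corresponds to the measure $E^0$ given by multiplication operators.

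\smallskip \noindent \emph{Step 5: the converse.}
Let $\rho$ be any representation of $L \wr S_n$. In $\sigma_\rho$, the group $G_A$ fixes every function that vanishes on the configurations meeting $A$. We determine when there are no other fixed vectors. Let $f$ be fixed by $G_A$.

If $G = G_H^*$, then $B \mapsto \int_{x_1 \in B} \nm{f(x)}^2 \, dx$ is a finite, absolutely continuous, $G_A$-invariant measure on $A$. By Lemma~\ref{l:move}, it is zero. So $\sigma_\rho$ is local, with measure $E^0$.

If $G = G_H$, consider the functions $X \to H$ that equal $h$ on the intersection of $A$ with a dyadic interval and equal $1$ elsewhere, with $h$ in a countable dense set. They show that $f(x)$ is fixed by the first copy of $H$ for almost all $x$ with $x_1 \in A$. So if $\rho$ is reduced, $\sigma_\rho$ is local, with measure $E^0$. On the other hand, if the first copy of $H$ fixes some $\xi \neq 0$, then the symmetrization of $1_{\bA} \otimes \xi$ is fixed by $G_{A_1}$ and is carried by configurations that meet $A_1$. Hence the representation $\rho$ found in Step~4 is reduced.

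Finally, an intertwiner of local representations commutes with $E$ and with $\Aut(\mu)$. So it induces an operator between the fibers, which intertwines the representations $\rho$ and determines the original operator. The converse is clear.
\end{proof}

\subsection{Equivalence relations}
Let $\cR$ be as in Example~(iii). Let $\cR^{[n]}$ be the countable Borel groupoid whose objects are the elements of $X^{[n]}$ and whose arrows are the bijections $\phi \colon F \to F'$ with $(x, \phi(x)) \in \cR$ for all $x \in F$.

A \emph{representation of $\cR^{[n]}$} consists of three pieces of data. The first is a finite measure $\nu$ on $X^{[n]}$ that is quasi-invariant under $\cR^{[n]}$ and satisfies $\nu\{F : F \cap N \neq \emptyset\} = 0$ for every $\mu$-null set $N$. The second is a measurable field of separable Hilbert spaces $\cK_F$. The third is a Borel family of unitaries $c(\phi) \colon \cK_F \to \cK_{F'}$ that respects composition. These data define a representation of $[\cR]$ on $\int^\oplus \cK_F \, d\nu(F)$:
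\[
(\sigma_{\nu, c}(g) f)(gF) = \Big(\frac{d(\nu \circ g)}{d\nu}(F)\Big)^{-1/2} c(g|_F) f(F).
\]
The element $g$ fixes all functions carried by configurations that miss $\supp g$, and the $\nu$-measure of the other configurations tends to $0$ with $\mu(\supp g)$. So $\sigma_{\nu, c}$ is continuous. Call $(\nu, c)$ \emph{reduced} if, for every $A$, every vector fixed by $[\cR]_A$ vanishes on the configurations that meet $A$.

\begin{prop} \label{p:dye}
The local representations of $[\cR]$ on separable Hilbert spaces are exactly the sums $\bigoplus_n \sigma_{\nu_n, c_n}$, where $(\nu_n, c_n)$ is a reduced representation of $\cR^{[n]}$. Their intertwiners are the bounded measurable fields of intertwiners between the $c_n$. In type $\mathrm{III}$, every representation of $\cR^{[n]}$ is reduced.
\end{prop}
\begin{proof}
By the Feldman--Moore theorem \cite{FM}, there are countably many Borel involutions in $[\cR]$ such that any two $\cR$-related points are exchanged by one of them. Restrict each of these involutions $\gamma$ to the sets $U \cup \gamma U$, with $U$ in a countable algebra that separates points, and let $\Gamma$ be the countable group generated by the restrictions. It contains an element that exchanges any two given related points while fixing any given finite set of other points. So every arrow of $\cR^{[n]}$ is the restriction of an element of $\Gamma$.

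Let $\sigma$ be local, with $E$ carried by $X^{[n]}$. Diagonalize $E$, writing $\cH = \int^\oplus \cK_F \, d\nu(F)$. The condition on null sets holds because $P_N = 1$ for null $N$. By equivariance of $E$, the measure $\nu$ is quasi-invariant under $\Gamma$, and $\Gamma$ acts through a Borel cocycle $c(\gamma, F)$. By locality, $c(\gamma, F) = 1$ for almost every $F$ that misses $\supp \gamma$. After we discard an invariant null set, $c(\gamma, F)$ depends only on $\gamma|_F$, and so defines a representation of $\cR^{[n]}$. Thus $\sigma$ and $\sigma_{\nu, c}$ agree on $\Gamma$.

For $g \in [\cR]$, the sets $\{F : g|_F = \gamma|_F\}$, $\gamma \in \Gamma$, cover $X^{[n]}$. By \eqref{eq:germ}, $\sigma(g) = \sigma_{\nu, c}(g)$. The pair $(\nu, c)$ is reduced because $E$ is the measure of Definition~\ref{df:local}. Conversely, a reduced pair gives a local representation by definition. An intertwiner commutes with $E$, so it is decomposable, and the description of intertwiners follows.

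In type $\mathrm{III}$, let $f$ be fixed by $[\cR]_A$. Then $B \mapsto \int |F \cap B| \, \nm{f(F)}^2 \, d\nu(F)$ is a finite, absolutely continuous, $[\cR]_A$-invariant measure on $A$. Hence it is zero.
\end{proof}

\section{The classification} \label{s:end}

It remains to understand the factor $\tau$ of Proposition~\ref{p:factor}. The irreducible representations of $\Aut(\mu)$ are known from Neretin's work \cite{Neretin92, NeretinBook}. We also need complete reducibility, which, as noted in \cite{Ibarlucia}, requires a further argument. We derive both facts from what we have proved so far, applied to the randomization of $\Aut(\mu)$ itself.

If $\theta$ is a representation of $H$ and $\nu$ is a finitely supported probability measure on $H$, write $\theta(\nu) = \int \theta(h) \, d\nu(h)$.

\begin{lemma} \label{l:expansion}
Let $\pi$ be a representation of $G_H$ and let $\xi$ be fixed by $\Aut(\mu)$. For each $n \geq 0$, there are commuting representations $\theta_n^1, \ldots, \theta_n^n$ of $H$ on a Hilbert space, none with a non-zero invariant vector, and a vector $\eta_n$ in that space, with the following properties. We have $\sum_n \nm{\eta_n}^2 = \nm{\xi}^2$, the vector $\eta_0$ is a $G_H$-invariant vector of $\pi$, and
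\[
\ip{\pi(h)\xi, \xi} = \sum_{n \geq 0} \ip{\theta_n^1(\nu) \cdots \theta_n^n(\nu) \eta_n, \eta_n}
\]
for every $h \in L^0(X, H)$ that takes finitely many values and has distribution $\nu$.
\end{lemma}
\begin{proof}
By Propositions~\ref{p:factor} and~\ref{p:wreath}, $\pi = (\tau \circ \alpha)\sigma$, where $\sigma = \bigoplus_n \sigma_{\rho_n}$ with $\rho_n$ reduced. Moreover, $\tau$ acts pointwise, through operators that commute with $\rho_n$. Let $\eta_n \in L^2(X^n; \cK_n)$ be the components of $\xi$, and let $\theta_n^i$ be the pointwise action of the $i$th copy of $H$. The vector $\eta_0$ is fixed by $\Aut(\mu)$ and by $L^0(X, H)$.

Invariance of $\xi$ means that $\eta_n(Tx) = \tau(T)\eta_n(x)$ for $T \in \Aut(\mu)$. So for $l \in H^n$, the function $x \mapsto \ip{\rho_n(l)\eta_n(x), \eta_n(x)}$ is invariant under $\Aut(\mu)$. Since $\Aut(\mu)$ is ergodic on $X^n$, this function is almost everywhere constant. The formula follows by splitting $X^n$ according to the value of $(h(x_1), \ldots, h(x_n))$.
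\end{proof}

\begin{prop} \label{p:autmu}
The representations $\tau_\lambda$ are irreducible and pairwise inequivalent. Every representation of $\Aut(\mu)$ is a direct sum of copies of them.
\end{prop}
\begin{proof}
The weak closure of $\Aut(\mu)$ in the bounded operators on $L^2(\mu)$ is the set of Markov operators \cite{Brown}. Let $a$ be a finite-rank operator on $L^2_0(\mu)$ with a bounded real kernel. For small $t > 0$, the operator $ta$ is the restriction of a Markov operator. So the von Neumann algebra generated by $\Aut(\mu)$ on $\bigoplus_n L^2_0(\mu)^{\otimes n}$ contains $\bigoplus_n t^n a^{\otimes n}$, and hence contains each $a^{\otimes n}$ separately. These operators generate the commutant of $S_n$ on $L^2_0(\mu)^{\otimes n}$. The first assertion now follows from Schur--Weyl duality.

Let $\pi$ be a representation of $\Aut(\mu)$. By \eqref{eq:hull}, the vectors that are fixed by the stabilizer of all the cells of some partition are dense. Let $\xi$ be such a vector, with partition $\cP$. It suffices to embed the subrepresentation generated by $\xi$ in a direct sum of tensor powers of $L^2(\mu)$.

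Put $M(T) = (\mu(Tc \cap c'))_{c, c' \in \cP}$. These matrices fill a convex polytope $\Delta$, and they classify the double cosets of the stabilizer of $\cP$. So
\[
\ip{\pi(T)\xi, \xi} = \Phi(M(T))
\]
for a continuous function $\Phi$ on $\Delta$.

Write $X = Y \times Z$ as a product of two atomless spaces, in such a way that $\cP$ is pulled back from $Z$. Put $H = \Aut(Z)$. Then $\Aut(\mu)$ contains the group $L^0(Y, H) \rtimes \Aut(Y)$, with continuous inclusion, and $\Aut(Y)$ fixes $\xi$. A step function $Y \to H$ with distribution $\nu$ has matrix $M(\nu) = \int M \, d\nu$. By Lemma~\ref{l:expansion},
\[
\Phi(M(\nu)) = \sum_n \Phi_n(\nu), \qquad \text{where } \Phi_n(\nu) = \ip{\theta_n^1(\nu) \cdots \theta_n^n(\nu)\eta_n, \eta_n}.
\]

In any representation, the projection onto the invariant vectors is a strong limit of convex combinations of group elements. So there is a net $(\omega_j)$ of finitely supported probability measures on $H$ such that $\theta_n^i(\omega_j) \to 0$ strongly for all $n$ and $i$, and $M(\omega_j) \to M_0 = (\mu(c)\mu(c'))_{c, c'}$. Substituting $t\nu + (1 - t)\omega_j$ for $\nu$ and passing to the limit gives
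\[
\Phi\big(tM(\nu) + (1 - t)M_0\big) = \sum_n t^n \Phi_n(\nu) \qquad (0 \leq t \leq 1).
\]
By uniqueness of the coefficients of a power series, $\Phi_n(\nu) = \Psi_n(M(\nu))$ for some function $\Psi_n$ on $\Delta$. On each segment in $\Delta$, the function $\Psi_n$ is a polynomial of degree at most $n$. By interpolation, $\Psi_n$ is a polynomial on a relatively open subset of $\Delta$, and then, following segments, on all of $\Delta$.

Taking $\nu$ to be a point mass shows that $\Psi_n \circ M$ is positive definite on $\Aut(Z)$. Since $(Z, \cP)$ and $(X, \cP)$ are isomorphic, it is positive definite on $\Aut(\mu)$ as well, and
\[
\ip{\pi(T)\xi, \xi} = \sum_n \Psi_n(M(T)).
\]
Each summand is a polynomial in matrix coefficients of $L^2(\mu)$, hence a matrix coefficient of a finite direct sum of tensor powers of $L^2(\mu)$. Being positive definite, it defines a normal positive functional on the von Neumann algebra generated by this direct sum. So its GNS representation embeds in a multiple of the direct sum. The subrepresentation generated by $\xi$ embeds in the sum of these GNS representations.
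\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}~(ii)]
Write $\pi = (\tau \circ \alpha)\sigma$ as in Proposition~\ref{p:factor}. By Proposition~\ref{p:autmu}, $\tau = \bigoplus_\lambda \tau_\lambda \otimes 1$. By Schur's lemma, $\sigma = \bigoplus_\lambda 1 \otimes \sigma_\lambda$, and each $\sigma_\lambda$ is local because $\sigma$ is.

Conversely, let $\pi = \bigoplus_\lambda (\tau_\lambda \circ \alpha) \otimes \sigma_\lambda$ with arbitrary local $\sigma_\lambda$. By Lemma~\ref{l:sameQ}, the measure $E$ of $\pi$ is that of $\bigoplus_\lambda 1 \otimes \sigma_\lambda$. By locality, the operator of a system acts on an elementary tensor in the summand $\lambda$ by
\[
U(a \otimes b) = \sum_I \tau_\lambda(\alpha(g_I))a \otimes E_I b.
\]
If $b$ is carried by $X^{[n]}$ and the systems tend to $T$, these vectors converge to $\tau_\lambda(T)a \otimes b$. So the factors given by Proposition~\ref{p:factor} are the obvious ones. Every intertwiner respects these factors, and Schur's lemma finishes the proof.
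\end{proof}

Theorem~\ref{th:wreath} follows from Theorem~\ref{th:main}, Proposition~\ref{p:wreath}, and the remark at the end of Section~\ref{s:pmp}. In the same way, Proposition~\ref{p:dye} gives the classification for Dye's groups.

\begin{theorem} \label{th:dye}
Let $\cR$ be an ergodic countable Borel equivalence relation on $(X, \mu)$. Consider representations of $[\cR]$ on separable Hilbert spaces.
\begin{enumerate}
\item[(i)] If $\cR$ is of type $\mathrm{III}$, they are exactly the sums $\bigoplus_n \sigma_{\nu_n, c_n}$, where $(\nu_n, c_n)$ is a representation of $\cR^{[n]}$.
\item[(ii)] If $\cR$ preserves $\mu$, they are exactly the sums $\bigoplus_{\lambda, n} \tau_\lambda|_{[\cR]} \otimes \sigma_{\nu_{\lambda, n}, c_{\lambda, n}}$, where $(\nu_{\lambda, n}, c_{\lambda, n})$ is a reduced representation of $\cR^{[n]}$.
\end{enumerate}
In both cases, the intertwiners are those coming from the groupoid representations.
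\end{theorem}

\begin{proof}[Proof of Corollary~\ref{c:nonsing}]
Apply Theorem~\ref{th:wreath}~(i) with $H$ trivial. The groups $\R \wr S_n$ are locally compact and virtually abelian, hence of type~$\mathrm{I}$, and the map $\rho \mapsto \sigma_\rho$ preserves commutants and direct integrals. By Mackey's theory of semidirect products, an irreducible representation of $\R \wr S_n$ is specified by real numbers $s_1 < \cdots < s_k$, multiplicities $n_1 + \cdots + n_k = n$, and irreducible representations of the groups $S_{n_j}$. It is induced from $\R^n \rtimes (S_{n_1} \times \cdots \times S_{n_k})$. Formula \eqref{eq:sigma} turns it into the stated tensor product.
\end{proof}

We record two further consequences. The first extends the theorem of \cite{Tsankov} to randomizations.

\begin{cor}
If $H$ is an oligomorphic Polish group, then $G_H$ has countably many irreducible representations, and every representation of $G_H$ is a direct sum of irreducibles.
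\end{cor}
\begin{proof}
The group $H \wr S_n$ is oligomorphic, so it has both properties by \cite{Tsankov}. Apply Theorem~\ref{th:wreath}~(ii).
\end{proof}

The second is an analogue of Schoenberg's theorem for the space of probability densities, which is the homogeneous space $\Aut^*(\mu)/\Aut(\mu)$.

\begin{cor}
The continuous positive definite functions on $\Aut^*(\mu)$ that are bi-invariant under $\Aut(\mu)$ are exactly the functions
\[
\phi(T) = \sum_{n \geq 0} \int_{\R^n} \prod_{j=1}^n \Big( \int_X (T')^{1/2 + is_j} \, d\mu \Big) \, dm_n(s),
\]
where the $m_n$ are symmetric positive measures on $\R^n$ with $\sum_n m_n(\R^n) < \infty$.
\end{cor}
\begin{proof}
The $\Aut(\mu)$-fixed vectors of $\sigma_{\rho_n}$ are the constant functions whose value is fixed by $S_n$. Let $m_n$ be the spectral measure of this value for the action of $\R^n$, and use \eqref{eq:sigma}. Every finite symmetric measure arises in this way.
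\end{proof}

\section{Property (T)} \label{s:T}

Recall that $(Q, \kappa)$ is a \emph{Kazhdan pair} for $H$ if $Q \sub H$, $\kappa > 0$, and
\[
\sup_{h \in Q} \nm{\theta(h)\eta - \eta} \geq \kappa \nm{\eta}
\]
for every representation $\theta$ without non-zero invariant vectors and every vector $\eta$. The group has \emph{property (T)} if there is such a pair with $Q$ compact. In an arbitrary representation, a vector that is almost fixed by $Q$ is then close to an invariant vector; see \cite[Chapter~1]{BHV}. We use the theorem of Ibarluc\'ia~\cite{Ibarlucia} that $\Aut(\mu)$ has a finite Kazhdan set $Q_0$.

\begin{proof}[Proof of Theorem~\ref{th:T}]
Let $(Q, \kappa)$ be a Kazhdan pair for $H$ with $Q$ compact. Fix a set $A$ of measure $1/2$. For $h \in H$, let $h_A \in L^0(X, H)$ be equal to $h$ on $A$ and to $1$ elsewhere. We show that
\[
Q_0 \cup \{h_A : h \in Q\}
\]
is a Kazhdan set for $G_H$. It is compact, and it is finite if $Q$ is.

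Suppose that a representation $\pi$ has a unit vector that is moved sufficiently little by this set. That vector is close to a unit vector $\xi$ fixed by $\Aut(\mu)$, and we may assume that $\sup_{h \in Q} \nm{\pi(h_A)\xi - \xi} < \kappa/2$. Apply Lemma~\ref{l:expansion} to $\xi$. For $S \sub \{1, \ldots, n\}$, put $\theta_n^S = \prod_{i \in S} \theta_n^i$. The distribution of $h_A$ is $(\delta_1 + \delta_h)/2$, so
\[
\nm{\pi(h_A)\xi - \xi}^2 = \sum_{n \geq 1} 2^{-n} \sum_S \nm{\theta_n^S(h)\eta_n - \eta_n}^2.
\]
If $1 \notin S$, then
\[
\nm{\theta_n^1(h)\eta_n - \eta_n}^2 \leq 2\nm{\theta_n^S(h)\eta_n - \eta_n}^2 + 2\nm{\theta_n^{S \cup \{1\}}(h)\eta_n - \eta_n}^2.
\]
Summing over the $2^{n-1}$ such sets $S$, we obtain
\[
\nm{\pi(h_A)\xi - \xi}^2 \geq \frac14 \sum_{n \geq 1} \nm{\theta_n^1(h)\eta_n - \eta_n}^2.
\]
The representation $\bigoplus_{n \geq 1} \theta_n^1$ has no non-zero invariant vectors. Taking the supremum over $h \in Q$ gives
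\[
\frac{\kappa^2}{4} > \frac{\kappa^2}{4} \sum_{n \geq 1} \nm{\eta_n}^2 = \frac{\kappa^2}{4}\big(1 - \nm{\eta_0}^2\big).
\]
Hence $\eta_0$ is a non-zero invariant vector of $\pi$.
\end{proof}

Two problems remain.

\smallskip \noindent \textbf{Questions:}
\begin{enumerate}
\item Is every unitary representation of a Roelcke precompact Polish group on a separable Hilbert space a direct integral of continuous irreducible representations? Direct sums do not suffice, as the integral of the $\kappa_s$ over an interval shows.
\item Does Theorem~\ref{th:main}~(ii) hold for ergodic full groups that preserve an infinite $\sigma$-finite measure, with the Schur functors applied to the whole Koopman representation?
\end{enumerate}

\end{document}
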